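# Least area surfaces and simple loops in hyperbolic 3–manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The simple loop conjecture asserts that a map from a closed, oriented surface to an oriented 3–manifold is $\pi_1$–injective if it kills no essential simple loop. This article proves the conjecture for all hyperbolic 3–manifolds after passage to a finite cover of the surface that depends only on its genus. In fact, the kernel of any non-injective map contains a loop whose number of double points is bounded in terms of the genus. This gives a criterion for the germ of a least area surface to extend to a complete hyperbolic metric, with no assumption on the second fundamental form.

**AMS Classification** 57K32; 53A10, 30F40

**Keywords** Hyperbolic 3–manifold, minimal surface, simple loop conjecture

## 1 Introduction

A map from a closed, oriented surface $\Sigma$ to a closed hyperbolic 3–manifold is homotopic to a map of least area if it kills no essential simple loop [SY, SU]. The metric and second fundamental form of a closed minimal surface define a point in Taubes' moduli space $\mathcal H$ of minimal hyperbolic germs [Ta]. Every germ extends to a hyperbolic metric near $\Sigma\times\{0\}$ in $\Sigma\times\mathbb R$, and Taubes shows that it has a complete extension when the second fundamental form is small. Do the least area surfaces just mentioned always have a complete extension? They do exactly when their holonomy is faithful. So the question is the hyperbolic case of the simple loop conjecture [Ki, Problem 3.96]. This article answers it up to a finite cover of $\Sigma$ that is independent of both the map and the 3–manifold.

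Gabai [Ga] proved the conjecture for maps between surfaces. It is also known for Seifert fibered spaces [Ha], graph manifolds [RW] and Sol manifolds [Ze]. Its analog for arbitrary representations into $\mathrm{SL}_2(\mathbb C)$ is false [CM, Lo]. Indeed, Louder finds for every $k$ a non-injective representation that kills no loop with at most $k$ double points. To my knowledge, no bound on the number of double points that is uniform over hyperbolic 3–manifolds was known.

Several ideas below are borrowed. Least area surfaces are used through the theorems of Freedman, Hass and Scott [FHS]. The area estimate in Section 3.4 is that of the 6–theorem [Ag, La], and Bart [Ba] studied the survival of a fixed immersed surface under Dehn filling. The surfaces that wind around a cusp in Section 3.2 go back to Anderson and Canary [AC1]. The manifolds assembled in Section 3.3 resemble the geometric limits of Ohshika and Soma [OS]. The use of limits to follow long product regions is in the spirit of Biringer and Souto [BS].

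The rest of this section states the results. Section 2 glues covering spaces along least area surfaces. Section 3 reduces the problem to manifolds without short geodesics, and Sections 4 and 5 treat these. Section 6 assembles the proofs.

### 1.1 The theorem

In what follows, $\Sigma$ is a closed, oriented surface of genus at least 2. Hyperbolic 3–manifolds are oriented and have sectional curvature $-1$.

**Theorem 1.1.** *There is an integer $k$, depending only on the genus of $\Sigma$, with the following property. If a map from $\Sigma$ to a complete hyperbolic 3–manifold is not $\pi_1$–injective, then it kills an essential loop with at most $k$ double points.*

**Theorem 1.2.** *There is a finite cover $\Sigma'\to\Sigma$ with the following property. A map from $\Sigma$ to a complete hyperbolic 3–manifold is $\pi_1$–injective if and only if its pull-back to $\Sigma'$ kills no essential simple loop.*

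The conjecture itself says that $k=0$ works, and this is not proved here. The integer $k$ comes from a compactness argument and is not explicit.

### 1.2 Consequences for $\mathcal H$

The energy function of a map assigns to each marked conformal structure on its domain the least energy in the homotopy class. This function on Teichmüller space is proper when the holonomy is quasi-Fuchsian [GW]. The cover $\Sigma'$ supplies a converse.

**Theorem 1.3.** *Let $f$ map $\Sigma$ to a closed hyperbolic 3–manifold, and let $f'$ be its pull-back to $\Sigma'$.*

1. *If $f'$ kills no essential simple loop, then the germ of any least area surface homotopic to $f$ extends to a complete hyperbolic metric on $\Sigma\times\mathbb R$.*
2. *The holonomy of $f$ is faithful and quasi-Fuchsian if and only if the energy function of $f'$ is proper.*

### 1.3 Surfaces with punctures

The proof is inductive and requires punctures. Let $Y$ be a connected, oriented surface of finite type with $\chi(Y)<0$. A *curve* is an essential, non-peripheral simple loop. A *multicurve* is a set of disjoint, non-isotopic curves, and its *pieces* are the components of its complement.

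A homomorphism $\rho\colon\pi_1Y\to\mathrm{PSL}_2(\mathbb C)$ is *admissible* if it sends the loops around the punctures to parabolics. It is *$k$–injective* if it kills no essential loop with at most $k$ double points. A curve or multicurve is *parabolic* if $\rho$ sends its members to parabolics. Admissibility and $k$–injectivity are preserved by mapping classes, and by restriction to the pieces of a parabolic multicurve.

**Theorem 1.4.** *Given $Y$, there is an integer $k$ such that every admissible, $k$–injective homomorphism from $\pi_1Y$ to the fundamental group of a finite volume hyperbolic 3–manifold is injective.*

## 2 Gluing along least area surfaces

This section gives a criterion for a union of $\pi_1$–injective surfaces to be $\pi_1$–injective.

### 2.1 Upper and lower curves

Let $\sigma$ be an admissible, discrete and faithful representation of $\pi_1Y$, and put $Q_\sigma=\mathbb H^3/\sigma(\pi_1Y)$. The following description is due to Thurston and Bonahon [Th, Bo].

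The parabolic curves are partitioned into two multicurves, whose members have *type* upper and lower respectively. Each parabolic element is conjugate to a power of such a curve or of a peripheral loop. There is an orientation preserving homeomorphism $Q_\sigma\cong Y\times\mathbb R$ under which the cusps have these forms:

- (punctured disk)$\,\times\,\mathbb R$ for a puncture;
- (annulus)$\,\times\,[1,\infty)$ for an upper curve;
- (annulus)$\,\times\,(-\infty,-1]$ for a lower curve.

Each end of the complement of the cusps is geometrically finite or degenerate. In the degenerate case, a sequence of pleated surfaces homotopic to its cross-section exits the end.

A *level surface* is a proper embedding of $Y$ that is properly homotopic to $Y\times\{0\}$. The deep part of an upper cusp lies above any level surface, and that of a lower cusp lies below.

The next notation makes sense for any admissible homomorphism. Let $\gamma$ belong to a parabolic multicurve. A lift of $\gamma$ to the universal cover of $Y$ borders two lifted pieces, called *left* and *right*. Conjugate so that $\gamma$ acts on the upper half-space by $z\mapsto z+1$, and put $x=\operatorname{Im}z$. This is the *cusp picture* of $\gamma$.

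The two pieces induce opposite orientations on $\gamma$. Name them so that a vertical half-plane $\{x=\text{constant}\}$ has its upper side towards increasing $x$ when viewed as the end of the left piece. Viewed as the end of the right piece, it has its upper side towards decreasing $x$. Limit sets in this picture are regarded as subsets of $\mathbb C$.

### 2.2 Least area pieces

Let $N$ have finite volume. Remove disjoint cusp neighborhoods to get a compact manifold $N_0$, and give $N_0$ a metric that is a product near its boundary. An injective, admissible homomorphism from the group of a punctured surface to $\pi_1N$ determines a proper homotopy class of maps from the corresponding compact surface to $N_0$. These maps are injective on loops and on proper arcs, so the class has a representative of least area. Extend it vertically into the cusps and call it a *least area piece*.

The following facts are from [FHS, Theorems 5.1 and 6.2, and Section 7]. They concern incompressible least area maps to an irreducible 3–manifold, and their piecewise linear versions in [JR] serve equally well.

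- If such a map is homotopic to a two-sided embedding, then it is an embedding or it double covers a one-sided surface.
- If two such maps are homotopic to disjoint two-sided embeddings, then their images are disjoint or equal.

**Lemma 2.1.** *Let $\sigma\colon\pi_1Y\to\pi_1N$ be injective and admissible. Fix a parabolic multicurve, non-empty if $Y$ is closed. Its least area pieces lift to disjoint, embedded surfaces in $Q_\sigma$. Moreover:*

1. *A curve of the multicurve is upper if and only if, in its cusp picture, the right piece lies on the lower side of the left piece.*
2. *If all the curves are upper, then the pieces are isotopic, outside the cusps, to $Y\times\{2\}$. If all are lower, they are isotopic to $Y\times\{-2\}$. Given a non-empty multicurve of each kind, both statements hold simultaneously.*
3. *A parabolic curve in a piece has the same type for that piece as it has for $Y$.*
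4. *If a horizontal line in the cusp picture strictly separates the two limit sets, with the left one at larger $x$, then the curve is upper.*

*Proof of Lemma 2.1.* The pieces are homotopic to disjoint embeddings: cut $Y\times\{0\}$ along the multicurve and join the boundary circles to their cusps by vertical annuli. For the second assertion use the heights $\pm2$ instead.

The preimage of $N_0$ is obtained from $Q_\sigma$ by removing the cusps and some embedded horoballs. These horoballs are collars on boundary planes, so the embeddings can be isotoped off them, and the results of [FHS] apply. Their exceptional cases do not occur, because the group of a piece is its own normalizer and distinct pieces have non-conjugate groups. So the least area pieces are embedded and disjoint. By Waldhausen [Wa], they are isotopic to the original embeddings. This gives the first two assertions.

For the third, add the given curve to the multicurve. The criterion in the first assertion is then the same for $Y$ as for the piece.

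For the fourth, note that the lifted left piece is a properly embedded plane that accumulates only on its limit set. It misses the region where $x$ is sufficiently negative. So the half-plane in $\mathbb C$ that contains the right limit set has a neighborhood on the lower side of this plane. The right piece is disjoint from the left, and therefore lies on that side. ∎

### 2.3 The gluing lemma

Let $Y_0,\dots,Y_s$ be surfaces with maps to $N$ that are injective and admissible on each component. Here $Y_0$ and $Y_s$ may be disconnected. For $j<s$, let $F_j$ be the complement of a neighborhood of a multicurve of upper curves in $Y_j$. Suppose that $F_j$ is identified with the complement of a neighborhood of a multicurve of lower curves in $Y_{j+1}$, compatibly with the orientations and the maps. For $0<j<s$, assume that both multicurves in $Y_j$ are non-empty. Let $X$ be the union of the $Y_j$ along the $F_j$, and assume that it is connected.

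**Lemma 2.2.** *The map $\pi_1X\to\pi_1N$ is injective. Any horoball over a cusp of $N$ with non-trivial stabilizer in $\pi_1X$ is preserved by a parabolic element that is conjugate in $\pi_1X$ into a component of some $Y_j$.*

*Proof of Lemma 2.2.* Represent the components of the $F_j$ by least area pieces. In the covering space for each component of $Y_j$, keep the closed region above $F_{j-1}$ and below $F_j$. (Only one condition applies if $j=0$ or $s$.) By Lemma 2.1, this region is homotopy equivalent to the component.

The two regions that border a least area piece lie on opposite sides of it. So the regions glue to a manifold without boundary that has a local isometry to $N$. This manifold is complete, since there are finitely many regions and the pieces are compact outside the cusps. It therefore covers $N$, and it is homotopy equivalent to $X$.

If the image of a horoball in this manifold meets a least area piece, then the horoball is preserved by a boundary loop of that piece. Otherwise the image lies in one region, and the stabilizer is conjugate into the group of that region. ∎

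## 3 Drilling a short geodesic

This section proves the following proposition. Here $c$ is a primitive closed geodesic in a finite volume manifold $N$, and $\hat N=N-c$. A *lift* of $\rho\colon\pi_1Y\to\pi_1N$ is an admissible homomorphism to $\pi_1\hat N$ that projects to $\rho$.

**Proposition 3.1.** *Given $Y$, there is $\varepsilon>0$ with the following property. Suppose that $c$ has length less than $\varepsilon$, and that $\rho$ is admissible and kills no curve. Then $\rho$ has a lift. If all of its lifts are injective, then so is $\rho$.*

The choice of $\varepsilon$ uses the Margulis lemma and the drilling theorem [HK, BB, FPS], in the following form. Given $L$, there is $\varepsilon$ such that the following hold whenever $c$ has length less than $\varepsilon$:

- $c$ has an embedded tube of radius $L$;
- $\hat N$ has a complete hyperbolic metric with $\operatorname{vol}\hat N<\operatorname{vol}N+\frac12$;
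- the meridian $\mu$ of $c$ has length greater than $L$ on the boundary of an embedded neighborhood of the new cusp.

The volume bound is the Schläfli formula along the cone deformation. Depth in the new cusp is measured from the boundary of this neighborhood. The number $L$ will be taken large in terms of $Y$.

### 3.1 A lift exists

Straighten a fixed triangulation of $Y$ whose triangles each have at most one ideal vertex. This represents $\rho$ by a proper map $f$ with area bounded in terms of $Y$. Let $T_r$ be the tube of radius $r$ about $c$. If $L$ is large, the coarea formula gives a regular value $r<L$ for which $f^{-1}(\partial T_r)$ maps to a curve of total length less than $2\pi\sinh r$. The latter is the length of the meridian on $\partial T_r$.

Let $Z$ be a component of $f^{-1}(T_r)$. The class of $f(\partial Z)$ in $H_1(\partial T_r)$ is a multiple of $\mu$, and the length bound makes it zero. So the meridional coordinate of $f|_{\partial Z}$ extends over $Z$. With the longitudinal coordinate of $f$, this gives a map $Z\to\partial T_r$ that is homotopic in $T_r$ to $f|_Z$ relative to $\partial Z$. Thus $f$ can be moved off $c$.

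### 3.2 Tight lifts

Assume from now on that all lifts are injective. A *$c$–curve* of a lift $\sigma$ is a curve $\gamma$ that $\sigma$ sends to the new cusp. Let $\mu$ denote the meridian that commutes with $\sigma(\gamma)$. These two parabolics are independent because $\rho(\gamma)\ne1$.

Define $\sigma^{(m)}$ by *bending* $\sigma$ along $\gamma$ by $\mu^m$. That is, map an annulus about $\gamma$ to the cusp torus, and change the map so that this annulus winds $m$ more times in the direction of $\mu$. Each $\sigma^{(m)}$ is a lift, and so is injective.

In the cusp picture, bending translates the right piece by $\mu^m$. By Lemma 2.1(1), the curve $\gamma$ has opposite types for large positive and large negative $m$. Call $\gamma$ *tight* for $\sigma$ if bending by one of $\mu^{\pm1}$ changes its type. Thus every $c$–curve can be made tight by bending. By Lemma 2.1(3), neither the type nor the tightness of $\gamma$ changes under bending along disjoint curves.

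**Lemma 3.2.** *A $c$–curve that crosses a parabolic curve is tight.*

*Proof of Lemma 3.2.* Let the $c$–curve $\gamma$ cross the parabolic curve $\delta$. Choose $a$ so that $\gamma$ has opposite types for $\sigma^{(a)}$ and $\sigma^{(a+1)}$. Apply Lemma 2.2 to these two copies of $Y$. The resulting complex $X$ is the union of the pieces of $\gamma$ and a torus with group $\langle\sigma(\gamma),\mu\rangle$, and every $\sigma^{(m)}$ factors through $\pi_1X$.

Consider the Bass–Serre tree of this decomposition of $X$. A passage through a torus vertex between a left edge and a right edge has an integer label that counts its winding along $\mu$. The labels are invariant under $\pi_1X$. An element of $\sigma^{(m)}(\pi_1Y)$ that crosses $\gamma$ translates an axis whose labels are all $m$. The other elements of $\sigma^{(m)}(\pi_1Y)$ fix a vertex.

By Lemma 2.2, $\sigma(\delta)$ commutes with a non-trivial element $u$ that is conjugate into the image of $\sigma^{(a)}$ or $\sigma^{(a+1)}$. Then $u$ preserves the oriented axis of $\sigma(\delta)$. It cannot fix this axis pointwise, since distinct boundary subgroups of a piece intersect trivially. So $u$ translates the same axis. Comparing labels gives $0\in\{a,a+1\}$. ∎

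Call a lift *tight* if all its $c$–curves are tight. The lemma has the following consequence.

**(3.1)** Bend $\sigma$ along a multicurve of $c$–curves that contains all its non-tight $c$–curves. If the members of this multicurve are tight for the new lift, then the new lift is tight.

Indeed, consider any other $c$–curve of the new lift. If it crosses the multicurve, it is tight by Lemma 3.2. If not, it was already a tight $c$–curve of $\sigma$.

By Lemma 3.2, the non-tight $c$–curves of any lift form a multicurve. So (3.1) produces a tight lift $\sigma_0$.

### 3.3 Adding the meridians

If $B$ is a horoball over the new cusp, let $\mu_B$ be the meridian that preserves it.

**Lemma 3.3.** *There is a subgroup $H\subset\pi_1\hat N$ containing the image of $\sigma_0$, and a homomorphism $r\colon H\to\pi_1Y$ with $r\sigma_0=\mathrm{id}$, that have the following property. Suppose that a non-trivial element of $H$ preserves $B$, or that the axis of an element of $H$ enters $B$ to depth greater than $d$. Then $\mu_B\in H$ and $r(\mu_B)=1$. Here $d$ depends only on $Y$.*

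*Proof of Lemma 3.3.* The first part of the proof constructs $H$ and treats stabilizers. The second part treats axes.

**Part 1.** For $j\ge0$, obtain $\sigma_{j+1}$ by bending each upper $c$–curve of $\sigma_j$ once so that it becomes lower. Obtain $\sigma_{-j-1}$ by bending each lower $c$–curve of $\sigma_{-j}$ once so that it becomes upper. Stop in either direction if there is nothing to bend. All of these lifts are tight by (3.1), so each step is possible.

Let $X_j$ be the complex formed by the copies of $Y$ with index between $-j$ and $j$. By Lemma 2.2, $H_j=\pi_1X_j$ is a subgroup of $\pi_1\hat N$. Put $H=\bigcup_jH_j$, and let $r$ be induced by the identity map on each copy of $Y$. At each bent curve, the old and new annuli form a torus. The meridian is a loop on this torus, and $r$ kills it.

Every $c$–curve of every $\sigma_i$ is conjugate in $H$ to a bent curve. This is clear for $i=0$. For $i>0$, the upper $c$–curves are bent at the next step. A lower one was either bent at the previous step or is disjoint from those that were, since they are all lower. In the latter case it is a $c$–curve of $\sigma_{i-1}$, and induction applies. The case $i<0$ is symmetric.

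With the last assertion of Lemma 2.2, this proves the lemma when $B$ has non-trivial stabilizer in $H$.

**Part 2.** It remains to show that the convex hull of the limit set of $H_j$ does not pass depth $d$ in a horoball $B$ with trivial stabilizer.

The group $\pi_1Y$ has no free splitting relative to its peripheral subgroups, and consecutive copies of $Y$ share non-trivial subgroups. Hence $H_j$ has no free splitting relative to its parabolics. It follows that the boundary of its convex core is incompressible. Since $\chi(X_j)=\chi(Y)$, this boundary has area at most $4\pi|\chi(Y)|$. So each boundary point lies on an essential loop of length at most some $d=d(Y)$.

At depth greater than $d$ in $B$, such a loop would define an element that preserves $B$. Thus the part of $B$ at depth greater than $d$ misses the boundary of the convex hull. It cannot lie inside the hull. Indeed, it embeds in $\mathbb H^3/H_j$, and the injectivity radius is bounded above on the convex core [Bo, Ca]. So it lies outside the hull. ∎

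### 3.4 An area estimate

*Proof of Proposition 3.1.* Take $L$ large enough for Section 3.1 and so that $Le^{-d}>2\pi$. Suppose that $\rho$ is not injective. Then some $w\in H$ is trivial in $\pi_1N$ and has $r(w)\neq1$. Any such $w$ is a product of conjugates in $\pi_1\hat N$ of non-zero powers of $\mu$. Choose $w$ and the product so as to minimize the number $m$ of factors.

If $w$ were parabolic, it would be a power of some $\mu_B$, and Lemma 3.3 would give $r(w)=1$. So $w$ is loxodromic. The product defines a proper map to $\hat N$ from a disk with $m$ punctures, with boundary the closed geodesic of $w$. This map can be built from $2m-1$ geodesic triangles, so its area is less than $2\pi m$.

Fix a regular value $t>d$ of the depth. For a given puncture, let $E$ be the component of the set at depth at least $t$ that contains a neighborhood of that puncture.

Suppose that $E$ meets the boundary of the disk. Join the boundary to the puncture by a simple arc in $E$, and lift the arc so that it starts on the axis of $w$. It lies in a horoball $B$ to which Lemma 3.3 applies. Cutting along the arc multiplies $w$ by a power of $\mu_B$. The new element lies in $H$, has the same image under $r$, and is a product of $m-1$ factors. This contradicts the choice of $w$.

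So $E$ has an outer boundary circle $\alpha$ that maps to the torus at depth $t$. It bounds a punctured disk, and hence represents a power of $\mu$. By the minimality of $m$, it encloses only the given puncture. Thus the power is non-zero, and $\alpha$ has length at least $Le^{-t}$.

Different punctures give different circles. The coarea formula now bounds the area from below by
$$m\int_d^\infty Le^{-t}\,dt>2\pi m,$$
which is a contradiction. ∎

## 4 Convergent sequences

Call a group *$\varepsilon$–thick* if it has no loxodromic element of translation length less than $\varepsilon$. Parabolics are allowed. This section and the next prove the following.

**Proposition 4.1.** *Given $Y$ and $\varepsilon$, there is an integer $k$ such that every admissible, $k$–injective homomorphism from $\pi_1Y$ to a torsion free, $\varepsilon$–thick lattice is injective.*

Fix $\varepsilon$ and use induction on the number of curves in a pants decomposition of $Y$. Suppose that the proposition fails for $Y$. Then there are admissible homomorphisms $\rho_n$ to such lattices that are $n$–injective but not injective. The induction hypothesis gives the following for large $n$:

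**(4.1)** $\rho_n$ is injective on each piece of each non-empty parabolic multicurve.

Subsequences are taken below without comment. In particular, after applying mapping classes, a sequence of multicurves can be assumed constant.

Let $Z$ be either $Y$ or a piece of a parabolic multicurve. A *remarking* of $\rho_n|_Z$ is its composition with a mapping class of $Z$ that fixes the punctures, followed by a conjugation. Say that $Z$ is *bounded* if some sequence of remarkings converges. This section shows that $Y$ is not bounded.

### 4.1 Limits

Let $\mathcal A(Z)$ be the set of admissible, discrete, faithful representations of $\pi_1Z$ with $\varepsilon$–thick image. It is closed.

**Lemma 4.2.** *Every limit of remarkings of $\rho_n|_Z$ lies in $\mathcal A(Z)$. An element that is parabolic in the limit is parabolic for large $n$.*

*Proof of Lemma 4.2.* Suppose that the limit is not discrete and faithful. Then some $a\ne1$ and its conjugates by the generators all map into a Zassenhaus neighborhood of the identity. Their images commute for large $n$. By $n$–injectivity they commute in $\pi_1Z$, which is impossible. The remaining claims hold because each translation length along the sequence is either zero or at least $\varepsilon$. ∎

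Two standard facts are needed.

**Strong convergence.** Suppose that discrete, faithful, admissible representations of a surface group converge, and that each parabolic of the limit is eventually parabolic along the sequence. Then the geometric limit equals the algebraic limit [Th, AC2, Ev], the latter being tame by [Bo]. This applies to every convergent sequence in $\mathcal A(Z)$, and it gives:

**(4.2)** If $\sigma_n\to\sigma$ in $\mathcal A(Z)$ and $\sigma_n(g_n)$ is bounded, then the $g_n$ lie in a finite set.

Call an equivariant surface *vertical* if, near each puncture, it is a vertical half-plane invariant under the parabolic. By (4.2), a vertical level surface in $Q_\sigma$ stays embedded under small vertical deformations whose holonomy lies in $\mathcal A(Z)$.

**Deformation.** Let $R\subset Q_\sigma$ be a region that is compact outside the cusps. Suppose that in the deep part of each cusp it is either empty or the region between two invariant Euclidean half-planes. Let $\rho$ be close to $\sigma$ and parabolic on the cusps that $R$ enters. Then $R$ has a nearby hyperbolic structure with holonomy $\rho$. Its boundary can be taken to be any nearby equivariant surface whose cusp parts are half-planes of the same slopes.

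On the compact part, this is the Ehresmann–Thurston principle [CEG, Theorem I.1.7.1]. In a cusp, use an isometry near the identity that conjugates the two parabolics, and interpolate on a compact collar.

### 4.2 Walls

Suppose that $Z$ is bounded. Fix generators of $\pi_1Z$ and a point of $\mathbb H^3$. Let $\mathcal K_D\subset\mathcal A(Z)$ be the compact set where the generators move this point by at most $D$.

Consider $\sigma\in\mathcal A(Z)$ with no lower curve and with degenerate lower end. The pleated surfaces far out in this end have no very short curves, since such a curve would be parabolic and would lie in an upper cusp. By Mumford's compactness theorem, $\sigma$ has remarkings in $\mathcal K_D$ based arbitrarily far out in the end, with $D$ depending only on $Z$ and $\varepsilon$. The same holds for upper ends. Fix such a $D$, large enough that $\mathcal K_D$ also contains the given limit of remarkings.

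For each $\sigma\in\mathcal K_D$, choose a vertical level surface in $Q_\sigma$. Extend it to a continuous family of vertical, equivariant immersions over the compact closure of a neighborhood $U$ of $\sigma$ among admissible representations. Take $U$ so small that these are level surfaces over $\overline U\cap\mathcal A(Z)$. Cover $\mathcal K_D$ by finitely many such sets $U_i$.

A *wall* for $\rho_n|_Z$ is the equivariant immersion that comes from a remarking in some $U_i$. Walls exist for large $n$. Normalize each puncture as for a left piece in Section 2.1. The *position* of a wall at that puncture is the $x$–coordinate of its half-plane.

**Lemma 4.3.** *There is a constant $C$ such that, for large $n$, each wall is the upper boundary of a metrically complete hyperbolic manifold with holonomy $\rho_n|_Z$. This manifold is homotopy equivalent to $Z$ and is of one of three kinds.*

- *A **slab**. Its lower boundary is another wall, whose position at each puncture is smaller by an amount between $1$ and $C$.*
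- *A **convex end**. This is a region between the wall and a strictly convex surface, together with the exterior of that surface.*
- *A **cusped end**. This is a region between the wall and vertical surfaces that represent the pieces $Z'$ of a non-empty parabolic multicurve. These are level surfaces in the manifolds $Q_{\rho_n|Z'}$, and their lower sides are attached.*

*The slabs and the regions just named come from finitely many compact families. The same holds with upper and lower exchanged.*

*Proof of Lemma 4.3.* Let $\sigma\in\overline U_i\cap\mathcal A(Z)$, and consider the side of $Q_\sigma$ below its wall. There are three cases.

First suppose that there is no lower curve and that the end is degenerate. Choose a remarking in $\mathcal K_D$ based far out in the end. Outside the cusps, its wall lies within a fixed distance of its base point. So this wall is below the first, and its positions are smaller by more than $2$. The two walls bound a product. Since the $U_i$ are open, the product deforms to a slab for all nearby representations.

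Next suppose that there is no lower curve and that the end is geometrically finite. The boundary of a large neighborhood of the convex core has a component below the wall. It is strictly convex, and it is a tilted half-plane in each cusp. Smooth it and deform the region between it and the wall. The deformed surface is still strictly convex, so its normal exponential map supplies a complete exterior.

Finally, suppose that there are lower curves. Represent the pieces $Z'$ of the lower multicurve by disjoint, embedded, vertical surfaces below the wall. These curves remain parabolic for nearby representations with $\varepsilon$–thick discrete image and no torsion, so the intervening region deforms. For a nearby remarking of $\rho_n|_Z$, the restriction to $Z'$ lies in $\mathcal A(Z')$ by (4.1). By (4.2), the deformed piece is a level surface in $Q_{\rho_n|Z'}$. Attach its lower side.

In each case the construction works on a neighborhood of $\sigma$. Finitely many such neighborhoods cover $\overline U_i\cap\mathcal A(Z)$. By Lemma 4.2, for large $n$ they contain all remarkings of $\rho_n|_Z$ that lie in $U_i$. ∎

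### 4.3 Descents

Start at a wall and attach slabs below it until a convex or cusped end is reached, or forever if none is. Call the resulting sequence of walls a *descent*.

The union is complete even when the descent is infinite. Indeed, a path of finite length stays at bounded depth in the cusps. At bounded depth, crossing a slab takes a definite length, because the slabs come from finitely many compact families.

Do the same above the wall. The two halves form a complete hyperbolic manifold without boundary, with fundamental group $\pi_1Z$ and holonomy $\rho_n|_Z$. So $\rho_n|_Z$ is injective and this manifold is $Q_{\rho_n|Z}$. In particular, **$Y$ is not bounded**.

This description of $Q_{\rho_n|Z}$ has two further consequences, after enlarging $C$.

**(4.3)** If a wall with position $x_0$ bounds a convex end below it, then the limit set lies in $\{x\ge x_0-C\}$.

Indeed, the vertical line over a limit point lies in the convex hull, and so misses the exterior of the convex surface.

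**(4.4)** If a wall bounds a cusped end below it, then the curves of its multicurve are lower curves for $\rho_n|_Z$.

## 5 Divergent sequences

This section completes the proof of Proposition 4.1 by cutting $Y$ into bounded pieces and comparing their positions.

### 5.1 Gaps

There is a parabolic multicurve whose pieces are all bounded. To see this, note that for large $n$ the homomorphism $\rho_n$ is non-abelian on every pair of pants. Thurston's spinning construction along a pants decomposition then gives pleated maps on the complement of the parabolic pants curves. Any curve of length less than $\varepsilon$ in these hyperbolic metrics is parabolic. Cut along the curves whose lengths tend to zero. By Mumford's theorem, the resulting pieces are bounded.

Let $\gamma$ be a curve of such a multicurve, and choose walls for the pieces. In the cusp picture of $\gamma$, the left and right walls have $x$–coordinates $x_L$ and $x_R$. Define the *gap* at $\gamma$ to be $x_L-x_R$. The two sides of $\gamma$ are allowed to belong to the same piece. A step in the descent of an adjacent piece lowers the gap by an amount between $1$ and $2C$.

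The base point of a convergent remarking can be taken on the horosphere of height $1$, at bounded distance from the wall. Two facts follow.

**(5.1)** If the gap at $\gamma$ is bounded, then the union of the adjacent pieces along $\gamma$ is bounded.

Indeed, Dehn twists about $\gamma$ move the right base point by integer translations. They can therefore bring it within bounded distance of the left base point. A fixed generating set for the union then has bounded displacement.

**(5.2)** Suppose that a wall bounds a cusped end. Cutting its piece along any of the curves of that end gives bounded pieces, with walls that change the old gaps by a bounded amount.

This holds because the curves lie in a finite list in the marking of the wall.

The next two lemmas explain what large gaps imply.

**Lemma 5.1.** *Let $\rho$ be admissible with discrete, torsion free image, and injective on the pieces of a parabolic multicurve. Suppose that in each cusp picture the left and right limit sets are at distance at least $2$. Then $\rho$ is injective.*

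*Proof of Lemma 5.1.* An element that is not conjugate into a piece translates an axis in the tree dual to the multicurve. Let $\xi_j$ be the parabolic fixed points of the successive edges on this axis. It is enough to show that these points are distinct. Consecutive ones are distinct because $\rho$ is injective on pieces.

Fix $l$. The claim is that for $j<l$, in the cusp picture with $\xi_j=\infty$, one has $|\xi_l-\xi_{j+1}|\le1$. This is trivial for $j=l-1$. Assume it for $j+1$, and use the cusp picture with $\xi_{j+1}=\infty$ and $\xi_j=0$. The hypothesis gives $|\xi_{j+2}|\ge2$, and so $|\xi_l|\ge1$.

The parabolic that fixes $\xi_j$ is $z\mapsto z/(bz+1)$, with $|b|\ge1$ by Shimizu's lemma. Its cusp picture has coordinate $\pm1/(bz)$. This coordinate vanishes at $\xi_{j+1}$ and has modulus at most $1$ at $\xi_l$. The claim follows, and it implies that $\xi_l\neq\xi_j$. ∎

**Lemma 5.2.** *Let $V$ be a piece of a non-empty parabolic multicurve. Let $\gamma\subset V$ be a parabolic curve that cuts $V$ into bounded pieces. If some choice of walls has gap tending to $+\infty$, then $\gamma$ is upper for $\rho_n|_V$ along a subsequence. If the gap tends to $-\infty$, then $\gamma$ is lower along a subsequence.*

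*Proof of Lemma 5.2.* The type is defined because of (4.1). By symmetry it is enough to treat $+\infty$. Use induction on the complexity of $V$, and follow the descents of the pieces one step at a time. Either the gap is bounded at some stage, or the descents terminate with the gap still tending to $+\infty$. This leaves three cases.

**Case 1: the descents terminate in convex ends.** By (4.3), a horizontal line separates the limit sets, with the left one at larger $x$. Lemma 2.1(4) shows that $\gamma$ is upper.

**Case 2: one descent terminates in a cusped end.** Cut $V$ along the multicurve of this end. By (5.2), the induction hypothesis applies to the component that contains $\gamma$. Lemma 2.1(3) then shows that $\gamma$ is upper in $V$.

**Case 3: the gap is bounded at some stage.** By (5.1), $V$ is bounded. Translate $x$ so that the corresponding base point has $x=0$. The original walls have $x_L\to+\infty$ or $x_R\to-\infty$. The two possibilities are symmetric, so assume the first.

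The curve $\gamma$ is parabolic in the limit representation of $\pi_1V$. Apply the last construction in the proof of Lemma 4.3 on the side of the limit that contains its cusp. If $\gamma$ is upper in the limit, then (4.4), with upper and lower exchanged, shows that it is upper for large $n$.

Suppose instead that $\gamma$ is lower in the limit. The construction shows that $Q_{\rho_n|V}$ contains an embedded region $E_n$ that is the lower side of a level surface in $Q_{\rho_n|Z'}$. Here $Z'$ is a subsurface of the right piece adjacent to $\gamma$, and the level surfaces converge. Let $\tilde E_n$ be the lift of $E_n$ that is adjacent to the cusp. It contains the part of the horosphere where $x$ exceeds some constant. So it contains the base point $p_n$ of the original left wall.

The distance from $p_n$ to $\partial\tilde E_n$ tends to infinity. Otherwise, elements $g_n\in\pi_1Z'$ would carry $p_n$ to within bounded distance of the base point for $Z'$. Then $\rho_n(g_n\gamma g_n^{-1})$ would be bounded, and (4.2) would put the $g_n$ in finitely many cosets of $\langle\gamma\rangle$. This would bound $x_L$.

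The generators of the left group move $p_n$ by a bounded amount. So they preserve $\tilde E_n$ for large $n$, and the left group is contained in the right group. This is impossible, since $\rho_n|_V$ is injective and the two groups meet in $\langle\gamma\rangle$. ∎

### 5.2 The contradiction

*Proof of Proposition 4.1.* Among all subsequences, choose a parabolic multicurve with bounded pieces that has the fewest curves. It is non-empty because $Y$ is not bounded. By (5.1), the absolute value of each gap tends to infinity, uniformly over all choices of walls. In particular, the gaps keep their signs during descents.

The claim is that there are disjoint parabolic curves $\gamma$ and $\delta$ such that

**(5.3)** $\gamma$ is upper in its component of $Y-\delta$, and $\delta$ is lower in its component of $Y-\gamma$.

If gaps of both signs occur, this follows from Lemma 5.2 and Lemma 2.1(3).

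Otherwise, by symmetry, assume that all gaps are positive. Every descent terminates, since an infinite one would make a gap negative. If all of them terminate in convex ends, then (4.3) and Lemma 5.1 show that $\rho_n$ is injective, which it is not. So some descent terminates in a cusped end. Let $\delta$ be a curve of that end; it is lower by (4.4). Let $\gamma$ be any curve of the chosen multicurve. By (5.2), its gap still tends to $+\infty$ after cutting along $\delta$. Lemma 5.2 and Lemma 2.1(3) now give (5.3).

Apply Lemma 2.2 with $Y_0=Y-\delta$ and $Y_1=Y-\gamma$, glued along $Y-(\gamma\cup\delta)$. Its hypotheses hold by (4.1) and (5.3), and the complex $X$ is $Y$. Thus $\rho_n$ is injective, a contradiction. ∎

## 6 The proofs of the theorems

*Proof of Theorem 1.4.* Take $\varepsilon$ from Section 3 and then $k$ from Proposition 4.1. The quantity
$$\operatorname{vol}N-\#\{\text{cusps of }N\}$$
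is non-negative [Ad]. Drilling a geodesic of length less than $\varepsilon$ lowers it by more than $\frac12$. So finitely many such drillings turn any $N$ into an $\varepsilon$–thick manifold.

The theorem holds for this last manifold by Proposition 4.1. Every lift of a $k$–injective homomorphism is $k$–injective. Hence Proposition 3.1 carries the theorem back through each drilling with the same $k$. ∎

*Proof of Theorem 1.1.* Take $k$ from Theorem 1.4, and let $\rho$ be $k$–injective with image $G$. A surjection from a closed surface group to an abelian group or to a non-trivial free product kills an essential simple loop. So $G$ is non-abelian and freely indecomposable.

A compact core of $\mathbb H^3/G$ is therefore irreducible and atoroidal, with incompressible boundary. To each boundary component of genus at least 2, glue a compact hyperbolic manifold with connected, totally geodesic boundary of that genus. The result is irreducible and atoroidal, and its fundamental group contains $G$. By Thurston's hyperbolization theorem, its interior is hyperbolic with finite volume. Theorem 1.4 shows that $\rho$ is injective. ∎

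*Proof of Theorem 1.2.* The loops with at most $k$ double points fall into finitely many mapping class group orbits. By Scott [Sc], the primitive root of a representative of each orbit lifts to a simple loop in some finite cover. Let $e$ bound the degrees of these covers. Let $\Sigma'$ correspond to the intersection of all subgroups of $\pi_1\Sigma$ with index at most $e$.

If a map is not $\pi_1$–injective, then it kills a loop in one of these orbits. It also kills the primitive root, because the target group is torsion free. This root lifts to a simple loop in a cover of degree at most $e$. Any component of the preimage of that loop in $\Sigma'$ is simple, essential and killed. The converse is immediate. ∎

*Proof of Theorem 1.3.* For the first assertion, $f$ is $\pi_1$–injective by Theorem 1.2. The corresponding cover is a complete hyperbolic manifold homeomorphic to $\Sigma\times\mathbb R$ [Bo]. A least area surface lifts to an embedded level surface there [FHS], and this gives the extension.

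For the second assertion, one direction is in [GW]. Suppose conversely that the energy function of $f'$ is proper. Then no mapping class of $\Sigma'$ with infinite order preserves the conjugacy class of the holonomy. The Dehn twist about a simple loop in the kernel would be such a class. So $f$ is $\pi_1$–injective by Theorem 1.2. Its image is either quasi-Fuchsian or a virtual fiber [Th, Bo, Ca]. In the latter case a power of the monodromy would preserve the holonomy of $f'$ up to conjugacy. So the image is quasi-Fuchsian. ∎
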